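\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\newcommand{\GR}{\Gamma_{\mathbb R}}
\newcommand{\kk}{\mathsf k}

\begin{document}
\title{The twisted fourth moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We give an asymptotic formula for
$$\sum_q \frac{W(q/Q)}{\phi(q)}\sumflat_{\chi \bmod q}|L(1/2,\chi)|^4
\Big|\sum_{h\le N}\frac{x_h\chi(h)}{\sqrt h}\Big|^2$$
that holds for arbitrary bounded coefficients $x_h$ and all $N\le Q^{1-\epsilon}$. Here $W$ is a fixed smooth function supported in $[1,2]$, and $\flat$ restricts the sum to primitive characters with $\chi(-1)=(-1)^\kappa$, where $\kappa\in\{0,1\}$ is fixed. The length $Q$ is a natural limit: beyond it the large sieve no longer gives even an upper bound of the right size.

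The corresponding questions for the mean square are well understood. Heath-Brown [HB1] and Conrey [C] found that the mean square modulo $q$ has a secondary term, smaller than the main term by about $q^{-1/2}$, which the conjectures of [CFKRS] do not predict. Conrey also found a reciprocity formula for the mean square twisted by $\chi(h)$, later refined by Young [Y1] and Bettin [Be]. For a prime modulus, arbitrary polynomials of length $q^{51/101-\epsilon}$ can be handled [BPRZ]. On average over $q$, Conrey, Iwaniec and Soundararajan reached the full range.

\begin{theorem}[CIS]
If $N\le Q^{1-\epsilon}$ and $\kappa=0$, then
$$\sum_q W(q/Q)\sumflat_{\chi\bmod q}|L(1/2,\chi)|^2\Big|\sum_{h\le N}\frac{x_h\chi(h)}{\sqrt h}\Big|^2$$
agrees with the prediction of {\rm [CFKRS]} to within $O(Q^{2+\epsilon}(N/Q)^{1/2})$.
\end{theorem}

The fourth moment was evaluated with a power saving by Young [Y2] for prime $q$ and by Wu [W] for all $q$. Short twists were introduced by Hough [Ho] and Zacharias [Z], and Gao, Wu and Zhao [GWZ] allow length $q^{1/22-\epsilon}$. For the zeta-function one has length $T^{1/4-\epsilon}$ [BBLR]. The work closest to ours is that of Conrey, Kwan, Lin and Turnage-Butterbaugh [CKLT]. They treat the mean square of twists of a $GL(2)$ cusp form with polynomials of length nearly $Q$, but they must also average over a segment of the critical line of length at least $Q^\epsilon$. That average deletes the terms $\chi(m)\overline\chi(n)$ with $m$ and $n$ of very different sizes, which are the main difficulty at the central point. For the untwisted sixth moment these terms were dealt with in [CLMR].

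To state the prediction, put $\GR(s)=\pi^{-s/2}\Gamma(s/2)$ and
$$\Lambda(\tfrac12+s,\chi)=q^{s/2}\GR(\tfrac12+\kappa+s)L(\tfrac12+s,\chi).$$
For $\alpha=(\alpha_1,\dots,\alpha_4)$ let
\begin{align*}
\Lambda_\alpha(\chi)&=\Lambda(\tfrac12+\alpha_1,\chi)\Lambda(\tfrac12+\alpha_2,\chi)
\Lambda(\tfrac12-\alpha_3,\overline\chi)\Lambda(\tfrac12-\alpha_4,\overline\chi),\\
S_\alpha(h,k)&=\sum_q\frac{W(q/Q)}{\phi(q)}\sumflat_{\chi\bmod q}\Lambda_\alpha(\chi)\chi(h)\overline\chi(k).
\end{align*}
Write $\sigma(\alpha)=\frac12\sum_j\alpha_j$ and $\Gamma_\alpha(z)=\prod_j\GR(\frac12+\kappa+\alpha_j+z)$. For a two-element set $J\subset\{1,2,3,4\}$, let $\beta$ be obtained from $\alpha$ by changing the signs of the entries indexed by $J$, and put
$$Z_{q,J}(h,k)=\sum_{\substack{h\prod_{j\notin J}n_j=k\prod_{j\in J}n_j\\ (n_1n_2n_3n_4,q)=1}}\ \prod_{j=1}^4n_j^{-1/2-\beta_j}.$$
This is continued analytically by factoring out $\prod_{i\notin J,\,j\in J}\zeta(1+\alpha_i-\alpha_j)$. With $\phi^*(q)$ the number of primitive characters modulo $q$, the prediction of [CFKRS] for $S_\alpha(h,k)$ is
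\begin{equation}\label{eq:M}
M_\alpha(h,k)=\sum_{(q,hk)=1}W(q/Q)\frac{\phi^*(q)}{2\phi(q)}\sum_Jq^{\sigma(\beta)}\Gamma_\beta(0)Z_{q,J}(h,k).
\end{equation}
The poles of the six terms cancel, so $M_\alpha$ is holomorphic near $\alpha=0$ [CFKRS, \S2.5].

Theorem \ref{thm:main} shows, unconditionally, that
$$\sum_{h,k\le N}\frac{x_hy_k}{\sqrt{hk}}\big(S_\alpha(h,k)-M_\alpha(h,k)\big)\ll Q^{1+\epsilon}(N/Q)^{15/32}.$$
For comparison, $M_0(1,1)$ has size $Q\log^4Q$. Theorem \ref{thm:second} shows that the secondary term of Heath-Brown and Conrey persists in the fourth moment. For even characters, $S_0(1,1)-M_0(1,1)$ is $Q^{1/2}$ times a cubic polynomial in $\log Q$, up to $O(Q^{7/32+\epsilon})$. For odd characters there is no such term.

We do not use the asymptotic large sieve. The fourth power $|L(1/2,\chi)|^4$ is $L(1/2,\chi)^4$ times the square of a normalized Gauss sum. The sum over $\chi$ therefore gives a Kloosterman sum, and Kuznetsov's formula evaluates the sum over $q$. This link between degree four and Kloosterman sums also underlies the reciprocity laws of [BLM] and [BK]. The six main terms and the secondary term all come from the Eisenstein series of level one. The rest of the spectrum is controlled by an eighth moment averaged over the level and weighted by the exceptional eigenvalues (Lemma \ref{lem:eighth}).

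\section{Initial considerations}

Throughout, $1\le N\le Q$, and $x_h,y_k$ have modulus at most $1$ and vanish for $h,k>N$. The value of $\epsilon$ may change from line to line. Until the last step we assume that $\alpha_j\ll1/\log Q$, that $|\alpha_i-\alpha_j|\gg1/\log Q$ for $i\ne j$, and that the $\Re\alpha_j$ are distinct. Write $\sigma=\sigma(\alpha)$ and $\prod_j\zeta(s+\alpha_j)=\sum d_\alpha(n)n^{-s}$. Let $\varepsilon_\chi=\tau(\chi)/(i^\kappa\sqrt q)$ be the root number, and put
$$V(y)=\frac1{2\pi i}\int_{(2)}\Gamma_\alpha(z)y^{-z}\frac{dz}z,\qquad
K_q(n)=\frac1{\phi(q)}\sumflat_{\chi\bmod q}\overline{\varepsilon}_\chi^{\,2}\chi(n).$$

\begin{lemma}[Approximate functional equation]\label{lem:afe}
We have $S_\alpha(h,k)=T_\alpha(h,k)+T_{-\alpha}(k,h)$, where
$$T_\alpha(h,k)=\sum_{(q,k)=1}W(q/Q)q^\sigma\sum_n\frac{d_\alpha(n)}{\sqrt n}V\Big(\frac{nh}{kq^2}\Big)K_q(nh\overline k).$$
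\end{lemma}

\begin{proof}
The functional equation gives $\Lambda_\alpha(\chi)=\overline\varepsilon_\chi^{\,2}\prod_j\Lambda(\frac12+\alpha_j,\chi)=\Lambda_{-\alpha}(\overline\chi)$. Apply Cauchy's theorem to $\Lambda_{\alpha+(z,z,z,z)}(\chi)(k/h)^z/z$ in the strip $|\Re z|\le2$, and expand the Dirichlet series on both edges.
\end{proof}

With $S(m,n;c)$ the Kloosterman sum, put
$$\mathcal S(n;c)=\tfrac12\big((-1)^\kappa S(n,1;c)+S(-n,1;c)\big),\qquad
\omega_g(n)=\frac{\mu^2(g)S(n,0;g)}{g\phi(g)}.$$

\begin{lemma}[Orthogonality with root numbers]\label{lem:orth}
For every integer $n$,
$$K_q(n)=\sum_{\substack{gc=q\\(g,c)=1}}\omega_g(n)\frac{\mathcal S(n\overline g^2;c)}c,\qquad
\frac{\mathcal S(n;c)}c=\sum_{\substack{gq=c\\(g,q)=1}}\mu(g)\omega_g(n)K_q(n\overline g^2).$$
\end{lemma}

\begin{proof}
It suffices to prove the identities with $S(n,1;c)$ in place of $\mathcal S(n;c)$ and with $K^*_q(n)=(q\phi(q))^{-1}\sum\tau(\overline\chi)^2\chi(n)$, summed over all primitive $\chi$, in place of $K_q(n)$. Both functions are twisted multiplicative in the same way: $K^*_{ab}(n)=K^*_a(n\overline b^2)K^*_b(n\overline a^2)$ for $(a,b)=1$. So we need only consider prime powers.

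If $q=p^j$ with $j\ge2$, the Gauss sums of imprimitive characters vanish and $K^*_q(n)=S(n,1;q)/q$, both sides being $0$ when $p\mid n$. If $q=p$, then $K^*_p(n)=S(n,1;p)/p+\omega_p(n)$. Indeed, for $p\nmid n$ the last term removes the principal character, and for $p\mid n$ both sides vanish.
\end{proof}

It follows that $\sum_{h,k}x_hy_k(hk)^{-1/2}T_\alpha(h,k)=\sum_{g\le2Q}\mathcal T(g)$, where
\begin{equation}\label{eq:Tg}
\mathcal T(g)=\sum_{\substack{h,k,n\\(k,g)=1}}\frac{x_hy_kd_\alpha(n)\omega_g(nh)}{\sqrt{hkn}}
\sum_{(c,gk)=1}\frac{\mathcal S(\xi;c)}cW\Big(\frac{gc}Q\Big)(gc)^\sigma V\Big(\frac\xi{c^2}\Big).
\end{equation}
Here $\xi=nh/(kg^2)$, which is read modulo $c$ inside $\mathcal S$.

\begin{lemma}[Large $g$]\label{lem:tail}
For $C\ge1$ we have $\sum_{g>C}\mathcal T(g)\ll Q^\epsilon(QC^{-3/2}+N)$.
\end{lemma}

\begin{proof}
By the second identity of Lemma \ref{lem:orth}, the sum is at most $Q^\epsilon$ times
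$$\sum_{m>C}\frac{\mu^2(m)}{m^2}\sum_{Q\le mq\le2Q}\frac1{\phi(q)}\sumflat_{\chi\bmod q}
\Big|\sum_{\substack{h,k,n\\(k,m)=1}}\frac{x_hy_kd_\alpha(n)S(nh,0;m)\chi(nh)\overline\chi(k)}{\sqrt{hkn}}V\Big(\frac{nh}{km^2q^2}\Big)\Big|.$$
The terms with $q=1$ contribute $O(NQ^\epsilon)$, since $|S(nh,0;m)|\le(nh,m)$.

For $q>1$ write $S(nh,0;m)=\sum_{b\mid(m,nh)}b\mu(m/b)$, and separate $h$ from $n$ according to the value of $(h,b)$. Insert the integral for $V$ and move it to $\Re z=\epsilon$. The inner sum is then bounded by $O(Q^\epsilon)$ integrals of
$$Q^\epsilon\sqrt m\,|A(\chi)B(\chi)|\prod_j|L(\tfrac12+\alpha_j+z,\chi)|$$
against a rapidly decaying weight. Here $A$ and $B$ are Dirichlet polynomials of length $N$ whose $h$th coefficient is $O(h^{-1/2})$.

Put $R=Q/m$. H\"older's inequality, the large sieve for $A^2$ and $B^2$, and Huxley's bound $R^{2+\epsilon}(1+|z|)^{O(1)}$ for the eighth moment [Hu] show that the sum over $q$ and $\chi$ is $\ll Q^\epsilon\sqrt m(R+N)$. Now sum over $m$.
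\end{proof}

\section{Sums of Kloosterman sums}

By a \emph{newform} $f$ we mean either a holomorphic or Maass cuspidal newform with trivial character, or an Eisenstein series with $L(s,f)=L(s+it,\psi)L(s-it,\overline\psi)$, where $\psi$ is primitive and $t$ is real. The Eisenstein series with $\psi=1$ is denoted by $E_t$.

Let $\ell_f$, $\lambda_f(n)$ and $t_f$ be the level, Hecke eigenvalues and spectral parameter of $f$, with $|t_f|=(\kk-1)/2$ in weight $\kk$. Put $\vartheta_f=|t_f|$ if $f$ is a Maass form with eigenvalue below $1/4$, and $\vartheta_f=0$ otherwise. By Kim and Sarnak [KS],
$$\vartheta_f\le\theta:=7/64,\qquad\lambda_f(n)\ll n^{\theta+\epsilon}.$$

If $\ell_f\mid\ell$, the oldforms of level $\ell$ generated by $f$ have an orthogonal basis indexed by $\delta\mid\ell/\ell_f$, each member having the same norm as $f$; see [BM], [Y3, \S8] and [PY, \S6]. Their normalized Fourier coefficients are
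\begin{equation}\label{eq:old}
\lambda_{f,\delta}(n)=\sum_{b\mid(\delta,n)}\xi_\delta(b)\sqrt b\,\lambda_f(n/b),\qquad
\lambda_{f,1}=\lambda_f,\qquad\xi_\delta(b)\ll\delta^\epsilon.
\end{equation}
The $\xi_\delta(b)$ are multiplicative and do not depend on $\ell$. For $f=E_t$, put $\lambda=\lambda_f(p)$ and $\eta=\lambda\sqrt p/(p+1)$. The nonzero values at powers of $p$ are then
\begin{equation}\label{eq:xi}
\begin{split}
(\xi_p(p),\xi_p(1))&=(1-\eta^2)^{-1/2}\,(1,-\eta),\\
(\xi_{p^j}(p^j),\xi_{p^j}(p^{j-1}),\xi_{p^j}(p^{j-2}))&=\frac{(1,-\lambda p^{-1/2},p^{-1})}{\sqrt{(1-p^{-2})(1-\eta^2)}}\qquad(j\ge2).
\end{split}
\end{equation}
In particular $\xi_\delta(b)\ll\delta^\epsilon(b/\delta)^{1/2}$ for $E_t$.

Let $\nu(\ell)=\ell\prod_{p\mid\ell}(1+1/p)$. The spectral weights define a positive measure $df$ on the newforms, independent of $\ell$. It is atomic on the cusp forms and equals $dt/(\pi|\zeta(1+2it)|^2)$ on the $E_t$, $t\in\mathbb R$. We abbreviate
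$$\int_{(\ell)}\ =\ \frac1{\nu(\ell)}\int_{\ell_f\mid\ell}\ \sum_{\delta\mid\ell/\ell_f}\ \cdots\ df.$$

Let $\ell=\ell_1\ell_2$ with $(\ell_1,\ell_2)=1$. Let $F\in C^3[0,\infty)$ vanish to order three at $0$ and decay rapidly along with its derivatives. Kuznetsov's formula ([DI], [KY], normalized as in [Mo]) states that
\begin{equation}\label{eq:kuz}
\sum_{\substack{\ell_1\mid c\\(c,\ell_2)=1}}\frac{S(\pm n\overline{\ell_2},m;c)}cF\Big(\frac{4\pi\sqrt{mn}}{c\sqrt{\ell_2}}\Big)
=\sqrt{\ell_2}\int_{(\ell)}\overline{\lambda^*_{f,\delta}(m)}\lambda_{f,\delta}(n)F^\pm(f).
\end{equation}
The star denotes the coefficients of the image under the Atkin--Lehner involution at $\ell_2$, which acts unitarily on each space of oldforms. For a Maass form or Eisenstein series with parity $\varepsilon_f$ and $t=t_f$,
$$F^+(f)=\frac{\pi i}{2\sinh\pi t}\int_0^\infty(J_{2it}-J_{-2it})F\frac{dx}x,\qquad
F^-(f)=2\varepsilon_f\cosh\pi t\int_0^\infty K_{2it}F\frac{dx}x.$$
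In weight $\kk$ we have $F^+(f)=i^\kk\int_0^\infty J_{\kk-1}F\,dx/x$ and $F^-(f)=0$.

For $a_n$ supported on $n\asymp Y$, Theorems 2 and 5 of [DI] give
\begin{equation}\label{eq:ls}
\int_{(\ell),\,|t_f|\le T}(1+\ell/Y)^{2\vartheta_f}\Big|\sum_na_n\lambda_{f,\delta}(n)\Big|^2
\ll Y^\epsilon(T^2+Y/\ell)\sum_n|a_n|^2.
\end{equation}

\begin{lemma}[Bessel transforms]\label{lem:bessel}
Let $F(x)=e^{\pm ix}w(x)$, where $w$ is supported on $x\asymp X$ and $x^jw^{(j)}\ll_jZ^j$ with $Z\ge2$. For every $A$,
$$F^+(f)\ll Z(1+|\log X|)\frac{1+X^{-2\vartheta_f}}{\sqrt{1+X}}\Big(1+\frac{|t_f|}{Z\sqrt{1+X}}\Big)^{-A}.$$
\end{lemma}

\begin{proof}
Let $\Psi(y)=\int F(x)\cos(xy)\,dx/x$, so that $\Psi^{(j)}(y)\ll X^j(1+X||y|-1|/Z)^{-A}$. In the non-holomorphic case the Mehler--Sonine formula gives
$$F^+(f)=\int_{\mathbb R}\Psi(\cosh v)\cos(2t_fv)\,dv.$$
The integrand decays rapidly outside the range $X(\cosh v-1)\ll Z$, and each derivative of $\Psi(\cosh v)$ costs $O(Z\sqrt{1+X})$. Integration by parts gives the bound. In weight $\kk$ argue in the same way from
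\begin{equation}\label{eq:J}
i^\kk J_{\kk-1}(x)=-\frac1\pi\int_0^\pi\sin(x\cos v)\cos((\kk-1)v)\,dv.\qedhere
\end{equation}
\end{proof}

\begin{lemma}[A positive test function]\label{lem:pos}
Fix $A$. For $T\ge1$ there is a function $h_T(f)\ge0$, with $h_T(f)\gg1$ for $|t_f|\le T$, such that for all $\ell,m,n$,
$$\int_{(\ell)}h_T(f)\overline{\lambda_{f,\delta}(m)}\lambda_{f,\delta}(n)
=c_T1_{m=n}+\sum_{\ell\mid c}\frac{S(m,n;c)}cH_T\Big(\frac{4\pi\sqrt{mn}}c\Big).$$
Here $c_T\ll T^2$, $H_T(x)\ll T^2x^A$ for $x\le1$, and $H_T(x)=\sum_\pm e^{\pm ix}w_\pm(x)$ with $x^jw_\pm^{(j)}\ll T^2(1+x)^{-1/2}$. Moreover $H_T^+(E_t)=h_T(E_t)$.
\end{lemma}

\begin{proof}
Start from the spectral form of Kuznetsov's formula with $h(t)=e^{-t^2/T^2}$. Its kernel is
$$\frac{2i}\pi\int_{\mathbb R}\frac{J_{2it}(x)h(t)t}{\cosh\pi t}\,dt=\frac4{\pi^2}\int_0^\infty\cos(x\cosh v)g(v)\,dv,$$
where $g(v)=\int_{\mathbb R}h(t)t\tanh(\pi t)\cos(2tv)\,dt$. Moving the $t$-contour down shows that for $x\le1$ the kernel is
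$$-\frac2\pi\sum_{\substack{\kk\le A+2\\ \kk\text{ even}}}(\kk-1)e^{(\kk-1)^2/4T^2}i^\kk J_{\kk-1}(x)+O(x^A).$$
For each even $\kk$, add Petersson's formula, whose kernel is $2\pi i^\kk J_{\kk-1}$, with the positive coefficient $\pi^{-2}(\kk-1)e^{\pm(\kk-1)^2/4T^2}$. We take the plus sign for $\kk\le A+2$ and the minus sign otherwise. This defines $h_T$ and cancels the displayed terms.

We have $(v\partial_v)^jg\ll T^2e^{-v/2}$. Substituting $y=\cosh v-1$ writes the first kernel in terms of
$$e^{\pm ix}\int_0^\infty e^{\pm ixy}g_1(y)\frac{dy}{\sqrt y},\qquad(y\partial_y)^jg_1\ll\frac{T^2}{1+y},$$
which has the required shape. The holomorphic kernel is treated likewise, using (\ref{eq:J}) and $y=1\mp\cos v$. The role of $g$ is now played by a cosine series, for which summation by parts gives $(v\partial_v)^jg\ll T^2$ on $[0,2\pi/3]$, and symmetrically near $\pi$.

The last assertion is the Sears--Titchmarsh inversion formula [I, Appendix B.5]. The holomorphic kernels contribute nothing to it, because $J_{\kk-1}$ is orthogonal to $J_{2it}-J_{-2it}$ with respect to $dx/x$.
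\end{proof}

\section{An eighth moment}

Put $\mathfrak c_f=\ell_f(1+|t_f|)^2$. For $K,H\ge1$ let
\begin{align*}
\mathcal L_f(K,H)&=\max_{0\le\eta\le1/4,\ |\tau|\le H}K^{4\min(\eta,\vartheta_f)}|L(\tfrac12+\eta+i\tau,f)|^8,\\
\Phi(K,H)&=\int_{\mathfrak c_f\le K,\ f\ne E_t}\mathcal L_f(K,H)\frac{df}{\mathfrak c_f}.
\end{align*}

\begin{lemma}[Eighth moment]\label{lem:eighth}
For each $\epsilon>0$ there is a constant $A$ such that $\Phi(K,H)\ll K^{1+\epsilon}H^A$.
\end{lemma}

The proof exchanges the level with its complementary divisor in the modulus of the Kloosterman sum. This device is due to Deshouillers and Iwaniec [DI], and was applied to low-lying zeros in [BCL]. We first enlarge the family, as Heath-Brown does in [HB2], so that the exchange lowers the conductor.

\begin{proof}
In this proof $K^\epsilon$ stands for $K^{O(\epsilon)}$ with absolute constants. We shall show that for $H\le K^\epsilon$ and $1\le P\le K$,
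\begin{equation}\label{eq:rec}
\Phi(K,H)\ll K^\epsilon\Delta,\qquad\Delta:=KP+P^{4\theta}\Phi(K^{1+\epsilon}/P,K^\epsilon).
\end{equation}
This suffices. Call $\rho$ admissible if $\Phi(K,H)\ll K^\rho H^A$ for some $A$. The convexity bound shows that some $\rho>1$ is admissible, and it also covers the case $H>K^\epsilon$ if $A$ is large. Taking $P=K^{(\rho-1)/(1+\rho-4\theta)}$ in (\ref{eq:rec}) shows that if $\rho>1$ is admissible, then so is $1+\frac23(\rho-1)$. Finitely many iterations give the lemma.

\medskip
\emph{Reduction to polynomials.} The Hecke relations give
$$L(s,f)^4=\sum_{(m,\ell_f)=1}\sum_n\frac{r(m,n)\lambda_f(n)}{(m^2n)^s},$$
where $r(m,n)\ll(mn)^\epsilon$ is multiplicative and independent of $f$, and $r(1,n)=d_4(n)$. Fix a non-negative $U\in C_c^\infty(0,\infty)$ that is positive on $[1,2]$ and gives a dyadic partition of unity. Put
$$a_n=r(m,n)n^{-1/2-i\tau}U(n/Y),\qquad D(f)=\sum_na_n\lambda_f(n).$$

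Apply the approximate functional equation to $L(s,f)^4$ with $\Re s=\frac12+\eta$, and separate variables by Mellin inversion. This bounds it by $K^\epsilon$ times a sum of $m^{-1}Y^{-\eta}\int_{|\tau|\le K^\epsilon}|D(f)|\,d\tau$ over $m$ and dyadic $Y$ with $m^2Y\le\mathfrak c_f^2K^\epsilon$. For the dual sum we have used $\mathfrak c_f^{-4\eta}(m^2Y)^\eta\ll K^\epsilon Y^{-\eta}$. Hence it is enough to prove, for fixed $m,\tau$ and $Y\le K^{2+\epsilon}$, that
\begin{equation}\label{eq:goal}
\int_{\mathfrak c_f\le K,\ f\ne E_t}(1+K^2/Y)^{2\vartheta_f}|D(f)|^2\frac{df}{\mathfrak c_f}\ll K^\epsilon\Delta.
\end{equation}

We also need to go back from polynomials to $L$-values. For $\Re s\ge\frac12+\epsilon$, the series $\sum_nr(m,bn)\lambda_f(n)n^{-s}$ is $L(s,f)^4$ times an absolutely convergent Euler product of size $O((mb\ell_f)^\epsilon)$. So (\ref{eq:old}) gives, for $\delta\le K^{O(1)}$, $|v|\le K^\epsilon$ and $\eta\in\{0,\vartheta_f\}$,
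\begin{equation}\label{eq:back}
\Big|\sum_na_nn^{iv}\lambda_{f,\delta}(n)\Big|^2\ll K^\epsilon Y^{2\eta}\int_{|y|\le K^\epsilon}|L(\tfrac12+\eta+\epsilon+iy,f)|^8dy+K^{-100}.
\end{equation}
This holds for $f\ne E_t$. It also holds for $E_t$ with $|t|>T_0$, where $T_0=K^\epsilon$ is chosen much larger than all the shifts $\tau,v,y$, because the poles then contribute negligibly. We call the $E_t$ with $|t|\le T_0$ \emph{polar}.

\medskip
\emph{The exchange.} Put $B=KP$. For a function $h$ on the spectrum let
$$\mathcal R(h)=\sum_bU(b/B)\int_{(b),\ f\text{ not polar}}h(f)\Big|\sum_na_n\lambda_{f,\delta}(n)\Big|^2.$$
We claim that if $F$ is as in Lemma \ref{lem:bessel}, with $Z\ll1$ and $YK^{-2-\epsilon}\le X\le K^3$, then
\begin{equation}\label{eq:switch}
\mathcal R(F^+)\ll K^\epsilon\sqrt{1+X}\,\Delta.
\end{equation}
Consider
$$\sum_{n_1,n_2}\overline{a_{n_1}}a_{n_2}\sum_{b,d}U(b/B)\frac{S(n_1,n_2;bd)}{bd}F(x),\qquad x=\frac{4\pi\sqrt{n_1n_2}}{bd}.$$
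Applying (\ref{eq:kuz}) at level $b$ gives $\mathcal R(F^+)$ plus polar terms. We may instead apply it at level $d$, with the test function $F(x)U(y/d)$, where
$$y=\frac{4\pi\sqrt{n_1n_2}}{xB}\asymp D_0:=\frac Y{BX}.$$
Only $d\asymp D_0$ occur. We compare the two expansions.

The polar terms are large, but they nearly cancel. The series $\sum_{\delta\mid b}\nu(b)^{-1}b^{-w}$ is $\delta^{-1-w}\zeta(1+w)$ times a product that is $O(\delta^\epsilon)$ for $\Re w\ge-1+\epsilon$. Therefore
$$\sum_{\delta\mid b}\frac{U(b/B)}{\nu(b)}=C_\delta+O(\delta^\epsilon B^{\epsilon-1}),\qquad
\sum_{\delta\mid d}\frac{U(y/d)}{\nu(d)}=C_\delta+O(\delta^\epsilon y^{\epsilon-1}),$$
with the \emph{same} constant $C_\delta$. The second error bound holds for all $y>0$ and survives applications of $y\partial_y$. Thus $C_\delta$ cancels for each $n_1,n_2,t,\delta$. Only $\delta\le K^{O(1)}$ occur, and (\ref{eq:xi}) gives $\sum_n|a_n\lambda_{E_t,\delta}(n)|\ll K^\epsilon\sqrt{Y/\delta}$. By Lemma \ref{lem:bessel}, the polar parts of the two expansions differ by
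$$\ll\frac{K^\epsilon Y}{\sqrt{1+X}}\Big(\frac1B+\frac1{D_0}\Big)\ll K^\epsilon\sqrt{1+X}\,KP.$$

In the other terms of level $d$ we separate $n_1$ and $n_2$ by Mellin inversion of $U$. By Lemma \ref{lem:bessel} we may assume $(1+|t_f|)^2\le K^\epsilon(1+X)$. Then
$$\mathfrak c_f\ll K^\epsilon D_0(1+X)\ll K^{1+\epsilon}/P.$$
For $f\ne E_t$ we have $Y/X\le K^{2+\epsilon}$, so (\ref{eq:back}) gives
$$(1+X^{-2\vartheta_f})\Big|\sum_na_nn^{iv}\lambda_{f,\delta}(n)\Big|^2
\ll K^\epsilon P^{4\theta}\mathcal L_f(K/P,K^\epsilon)+K^{-100}.$$
Also
$$\sum_{d\asymp D_0,\ \ell_f\mid d}\frac1{\nu(d)}\ll\frac1{\ell_f}\ll\frac{K^\epsilon(1+X)}{\mathfrak c_f}.$$
So these $f$ contribute $O(K^\epsilon\sqrt{1+X}\,\Delta)$.

For the non-polar $E_t$ we use $\int_0^T|\zeta(\frac12+\epsilon+it)|^{16}dt\ll T^{4+\epsilon}$, which follows from the fourth moment and convexity. They contribute $O(K^\epsilon(1+X)^{3/2})$. This is acceptable, since the sum over $d$ is empty unless $X\ll Y/B\ll K^{1+\epsilon}$. This proves (\ref{eq:switch}).

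\medskip
\emph{Positivity.} Apply Lemma \ref{lem:pos} with $T\le K$ and $A$ large, and divide $H_T$ into smooth dyadic pieces. The transforms of the pieces add up to $h_T$ on the polar terms. The diagonal contributes $O(K^\epsilon T^2B)$. The pieces with $X<K^{-\epsilon}$ are negligible. Those with $X>K^3$ do not occur in the sum of Kloosterman sums, and their polar terms are $O(T^2)$ by Lemma \ref{lem:bessel}. Each remaining piece is $T^2(1+X)^{-1/2}$ times a function to which (\ref{eq:switch}) applies. Hence
\begin{equation}\label{eq:hT}
\mathcal R(h_T)\ll K^\epsilon T^2\Delta.
\end{equation}
On the other hand, for $h\ge0$ we may keep only $\delta=1$ and obtain
\begin{equation}\label{eq:lower}
\mathcal R(h)\gg K^{-\epsilon}\int_{\ell_f\le K,\ f\ne E_t}h(f)|D(f)|^2\frac{df}{\ell_f}.
\end{equation}
Summing over dyadic $T$ proves (\ref{eq:goal}) without the factor $(1+K^2/Y)^{2\vartheta_f}$.

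That factor matters only when $Y\le K^{2-\epsilon}$. In this case take $F(x)=U(x/X)$ with $X=Y/K^2$. The power series for $J_{\pm2\vartheta_f}$ gives $F^+(f)\gg X^{-2\vartheta_f}$ when $\vartheta_f>0$. The other $f$ contribute $O(K^\epsilon\Delta)$ to $\mathcal R(F^+)$, by Lemma \ref{lem:bessel} and (\ref{eq:hT}) with $T=K^\epsilon$. Now (\ref{eq:switch}) and (\ref{eq:lower}) complete the proof of (\ref{eq:goal}).
\end{proof}

\section{Twisting}

We return to (\ref{eq:Tg}). Let $\widetilde W$ be the Mellin transform of $W$, and put $s=(1+u)/2$ and $F_u(x)=(x/4\pi)^uV((x/4\pi)^2)$. Then
\begin{multline}\label{eq:mellin}
\mathcal T(g)=\frac1{2\pi i}\int_{(4)}\widetilde W(u+\sigma)Q^{u+\sigma}
\sum_{\substack{h,k,n\\(k,g)=1}}\frac{x_hy_kd_\alpha(n)\omega_g(nh)}{k^{1-s}(nh)^s}\\
\times\sum_{(c,gk)=1}\frac{\mathcal S(\xi;c)}cF_u\Big(\frac{4\pi\sqrt\xi}c\Big)\,du.
\end{multline}

We arrange the sum over $c$ so that the index is coprime to the level. Fix a prime $p$, and fix conditions on $c$ at the other primes. Let $\mathcal K(\xi)$, $\mathcal K'(\xi)$ and $\mathcal K''(\xi)$ denote the sum with no condition at $p$, with $p\nmid c$, and with $p\mid c$, respectively. Suppose $v_p(\xi)\ge1$. Then $\mathcal S(\xi;pc)$ equals $-\mathcal S(\xi/p^2;c)$ if $p\nmid c$, and $0$ if $p\mid c$. Hence
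\begin{equation}\label{eq:local}
\mathcal K'(\xi)=\begin{cases}\mathcal K(\xi)+p^{-1}\mathcal K'(\xi/p^2)&\text{if }v_p(\xi)\ge1,\\
\mathcal K(\xi)-\mathcal K''(\xi)&\text{if }v_p(\xi)=0.\end{cases}
\end{equation}
We apply this repeatedly at each $p\mid gk$, until the condition $p\nmid c$ remains only at primes in the denominator. Every resulting sum is of the form (\ref{eq:kuz}).

Write $nh=Mn'$ with $M\mid(gk)^\infty$ and $(n',gk)=1$, and let $M/(kg^2)=M'/D$ in lowest terms. The sum over $c$ in (\ref{eq:mellin}) becomes
\begin{equation}\label{eq:spec}
\sum_{D\mid\ell\mid kg^2}\int_{(\ell)}b_{f,\ell}\,\overline{\lambda^*_{f,\delta}(1)}\,\lambda_{f,\delta}(1)\lambda_f(n')\widehat F_u(f),
\qquad b_{f,\ell}\ll D^{1/2}M'^{\theta+\epsilon}.
\end{equation}
Here $\widehat F_u=\frac12((-1)^\kappa F_u^++F_u^-)$. The coefficient $b_{f,\ell}$ and the involution may depend on $M,k,g$, but not on $n'$ or $u$.

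The Mellin transforms of the Bessel functions give, with $v=u-2z$,
$$F_u^\pm(f)=\frac1{4\pi i}\int\Gamma_\alpha(z)(2\pi)^{-v}c^\pm\,\Gamma(\tfrac v2+it_f)\Gamma(\tfrac v2-it_f)\frac{dz}z.$$
Here $c^+=\cos\frac{\pi v}2$, $c^-=\varepsilon_f\cosh\pi t_f$, and $0<\Re z<\frac12\Re u-\vartheta_f$. In weight $\kk$, the factor $c^+\Gamma\Gamma$ is replaced by $i^\kk\Gamma(\frac{\kk-1+v}2)/\Gamma(\frac{\kk+1-v}2)$. Thus $\widehat F_u(f)$ is holomorphic for $\Re u>2\vartheta_f$. Moving $z$ to the right, and using the exponential decay of $\Gamma_\alpha$, gives
$$\widehat F_u(f)\ll(1+|u|)^{O_A(1)}(1+|t_f|)^{-A}\qquad(2\vartheta_f+\epsilon\le\Re u\le4).$$
For $f=E_t$, put $r=it$ and $\gamma(w)=\GR(w+\kappa)/\GR(1-w+\kappa)$. The formula then simplifies to
\begin{equation}\label{eq:H}
8\widehat F_u(E_t)=\mathcal H(u,r):=\frac1{2\pi i}\int\Gamma_\alpha(z)\gamma(\tfrac u2+r-z)\gamma(\tfrac u2-r-z)\frac{dz}z.
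\end{equation}

Next we sum over $h$ and $n$. By the Hecke relations, for given $M$ this produces
\begin{equation}\label{eq:hecke}
\sum_{M_1M_2=M}d_\alpha(M_2)\sum_{b\le N}\frac{\mu(b)}{b^{2s}}
\sum_h\frac{x_{M_1bh}\lambda_{f,\delta}(h)}{h^s}\sum_n\frac{d_\alpha(bn)\lambda_f(n)}{n^s},
\end{equation}
where $b,h,n$ are coprime to $gk$. For $\Re s\ge\frac12+\epsilon$, the last sum is $\prod_jL(s+\alpha_j,f)$ times a holomorphic function of size $O(Q^\epsilon)$.

For each $f$ separately we move the $u$-integral to $\Re u=2\vartheta_f+2\epsilon$. Poles are crossed only when $f=E_t$, and we treat their residues in the next section. Let $\mathcal E(g)$ be the total of the shifted integrals. In it we may assume that $|u|$ and $|t_f|$ are at most an arbitrarily small power of $Q$.

Write $(M,kg^2)=k_1g_1$, with $k=k_1k_2$ and $g_1\mid g^2$. Then $D=k_2g^2/g_1$ and $|\omega_g(M)|\le g_1/(g\phi(g))$. On the new line,
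$$k^{s-1}M^{-s}\omega_g(M)b_{f,\ell}\ll Q^\epsilon\,\frac{\ell^{\vartheta_f}}{gk_1}\,M'^{\theta-1/2+\epsilon}.$$
The sums over $M'\mid(gk)^\infty$, $g_1$, $M_1$ and $b$ cost $Q^\epsilon$. By (\ref{eq:ls}) and partial summation, the sum over $h$ in (\ref{eq:hecke}), multiplied by $\ell^{\vartheta_f}$, has mean square $O(Q^\epsilon(1+N/\ell))$ with respect to $\int_{(\ell)}$. Unitarity and (\ref{eq:old}) give $\sum_\delta|\lambda^*_{f,\delta}(1)|^2\ll\ell^\epsilon$. Cauchy's inequality now yields
$$\mathcal E(g)\ll\frac{Q^\epsilon}g\sum_{k_1\le N}\frac1{k_1}\sum_{j\mid k_1g^2}\ \sum_{k_2\le N/k_1}\Big(\frac N{k_2}\Big)^{1/2}\mathcal M(jk_2)^{1/2},$$
where
$$\mathcal M(\ell)=\frac1\ell+\frac1\ell\int_{\substack{\ell_f\mid\ell,\ f\ne E_t\\|t_f|\le Q^\epsilon}}Q^{4\vartheta_f}
\max_{\substack{\vartheta_f\le\eta\le1/4\\|\tau|\le Q^\epsilon}}|L(\tfrac12+\eta+i\tau,f)|^8\,df.$$
The term $1/\ell$ accounts for the $E_t$. All the levels $jk_2$ are at most $K=Ng^2$, and Lemma \ref{lem:eighth} gives
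$$\sum_{\ell\le K}\mathcal M(\ell)\ll Q^\epsilon K(1+Q/K)^{4\theta}\ll Q^\epsilon Ng^2(Q/N)^{4\theta}.$$
Cauchy's inequality in $k_2$ therefore leads to
\begin{equation}\label{eq:E1}
\mathcal E(g)\ll Q^\epsilon N(Q/N)^{2\theta}.
\end{equation}

When $N=1$ we can do better. There is no sum over $h$ or $k$, and $\ell\mid g^2$. Only the fourth moment at level $\ell$ is needed, and this is $O(Q^\epsilon)$ by (\ref{eq:ls}) and the approximate functional equation for $L(s,f)^2$. Thus
\begin{equation}\label{eq:E2}
\mathcal E(g)\ll Q^{2\theta+\epsilon}/g\qquad(N=1).
\end{equation}

\section{The main terms}

Let $f=E_t$ and $r=it$. For a prime $p$ put
$$\lambda=p^r+p^{-r},\qquad\mathfrak d_p=(1-p^{2r-1})(1-p^{-2r-1}).$$
The contribution of $E_t$ to (\ref{eq:spec}) is $\widehat F_u(E_t)\,df$ times a product of local factors. With $v=v_p(\xi)$, the factor at $p$ is $\lambda_f(p^v)$ if there is no condition at $p$. We denote it by $G_v$ if the condition is $p\nmid c$.

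At level $p^j$ the Atkin--Lehner involution interchanges $E_t(p^iz)$ and $E_t(p^{j-i}z)$. So (\ref{eq:kuz}) and (\ref{eq:local}) give
$$G_{-j}=\frac{p^{j/2}\xi_{p^j}(1)\xi_{p^j}(p^j)}{\nu(p^j)}\quad(j\ge1),\qquad G_0=1-\frac{1+\xi_p(1)^2}{p+1},$$
and $G_v=\lambda_f(p^v)+G_{v-2}/p$ for $v\ge1$. By (\ref{eq:xi}), $G_v=0$ for $v\le-3$, and
$$G_{-2}=\frac1{p(p-1)\mathfrak d_p},\qquad G_{-1}=-\frac\lambda{p\mathfrak d_p},\qquad G_0=\frac{p+1-\lambda^2}{p\mathfrak d_p}.$$
From these values and the recursion one checks that
\begin{gather}
\Big(1-\frac1p\Big)\mathfrak d_p\sum_vG_vY^v=\frac{(1-p^{r-1}/Y)(1-p^{-r-1}/Y)}{(1-p^rY)(1-p^{-r}Y)},\label{eq:gen}\\
\Big(1-\frac1p\Big)\mathfrak d_p\Big(1-G_0-\frac{G_{-2}}{p(p-1)}\Big)=c_p,\label{eq:cp}
\end{gather}
where
$$c_p:=\frac1p-\frac1{p^2(p-1)}=\sum_{j\ge1}\frac{\phi^*(p^j)}{\phi(p^j)p^j}.$$

For given $g,h,k$, the sum over $n$ is an Euler product whose poles are those of $\prod_{j,\pm}\zeta(s+\alpha_j\pm r)$. By the symmetry $r\to-r$ it suffices to take the poles at
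$$u=u_i(r):=1-2\alpha_i-2r\qquad(1\le i\le4)$$
and to double their contribution.

\medskip
\emph{Completing the sum over $g$.} We shall use the residues for $g\le C$, and we first extend this sum to all $g$. Let $u=u_i(r)$ with $0\le\Re r\le\epsilon$. At $p\mid g$, with $v=v_p(h)$, the Euler factor is
$$\sum_{j\ge0}\frac{d_\alpha(p^j)}{p^{js}}\,\omega_p(p^{j+v})G_{j+v-2}\ll p^{(v+1)\epsilon}\frac{(p^2,h)}{p^3}.$$
At $p\mid k$, with $v=v_p(h/k)<0$, it is $O(p^{-|v|(1-\epsilon)})$. Move $r$ to $\Re r=\epsilon$. Including the residues met on the way, the contribution of $g$ to $T_\alpha(h,k)$ is
$$\ll Q(gQ)^\epsilon\frac{(h,k)}{\sqrt{hk}}\frac{(g^2,h)}{g^3}.$$
Since $(g,k)=1$, the terms $g>C$ contribute $O(Q^{1+\epsilon}C^{-2})$ to the sum over $h$ and $k$, for $C\le2Q$.

Once all $g$ are included, the Euler factor at $p\mid hk$ is $\sum_jd_\alpha(p^j)p^{-js}G_{j+v}$, where $v=v_p(h/k)$. At $p\nmid hk$ it is the same sum plus $1-G_0-G_{-2}/(p(p-1))$. By (\ref{eq:H}), (\ref{eq:gen}) and (\ref{eq:cp}), the residues contribute to $T_\alpha(h,k)$ the amount
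\begin{equation}\label{eq:R}
\sum_{i=1}^4\frac1{2\pi i}\int_{(0)}\widetilde W(u_i+\sigma)Q^{u_i+\sigma}\mathcal H(u_i,r)\mathcal D_i(r)\,dr.
\end{equation}
The factor $8$ in (\ref{eq:H}) has been absorbed by three factors of $2$: one from $dt/\pi$, one from the doubling, and one from $du=2\,ds$. Here $\mathcal D_i(r)=(k/h)^{u_i/2}\prod_p\mathcal D_{i,p}(r)$, with
\begin{equation}\label{eq:Dp}
\mathcal D_{i,p}(r)=[Y^v]\frac{1-p^{-r-1}/Y}{(1-p^rY)(1-p^{-r}Y)\prod_{j\ne i}(1-p^{r-1+\alpha_i-\alpha_j}/Y)}+c_p1_{p\nmid hk}.
\end{equation}
The symbol $[Y^v]$ denotes the Laurent coefficient on $|Y|=p^{-1/2}$. The product over $p$ is interpreted by factoring out
$$\frac1{\zeta(1+2r)}\prod_{j\ne i}\zeta(1+\alpha_j-\alpha_i)\zeta(1+\alpha_j-\alpha_i-2r).$$
The remaining factors at $p\nmid hk$ are $1+O(p^{2\Re r-2+\epsilon})$. Write $h/k=h'/k'$ in lowest terms. For $\epsilon\le\Re r\le\frac12-\theta$ we get
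\begin{equation}\label{eq:Dbound}
\mathcal D_i(r)\ll Q^\epsilon(1+|r|)^{O(1)}h'^{\,2\Re r-1/2}k'^{-1/2}.
\end{equation}
Moving $z$ to $\Re z=-2/5$ in (\ref{eq:H}) shows that
\begin{equation}\label{eq:Hpole}
\mathcal H(u_i,r)-\Gamma_\alpha(0)\gamma(\tfrac12-\alpha_i)\gamma(\tfrac12-\alpha_i-2r)
\end{equation}
is holomorphic and of polynomial growth for $0\le\Re r\le\frac12-\theta$.

We now move the contour in (\ref{eq:R}) to $\Re r=\frac12-\theta$. By (\ref{eq:Dbound}), the new integrals contribute $O(Q^\epsilon N(Q/N)^{2\theta})$ to the sum over $h$ and $k$. We cross poles of two kinds.

\medskip
\emph{The poles near $r=0$.} There is a pole at $r=(\alpha_j-\alpha_i)/2$, and it is crossed when $\Re\alpha_j>\Re\alpha_i$. So each set $J=\{i,j\}$ occurs exactly once. At this pole $u_i+\sigma=1+\sigma(\beta)$, and the numerator in (\ref{eq:Dp}) cancels the $j$th factor of the denominator. Expanding the four remaining factors gives
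$$p^{-vu_i/2}\mathcal D_{i,p}=Z_p+c_p1_{p\nmid hk},$$
where $Z_p$ is the Euler factor of $Z_{1,J}(h,k)$. The contribution of the pole is therefore
\begin{equation}\label{eq:main}
\frac12\widetilde W(1+\sigma(\beta))Q^{1+\sigma(\beta)}\prod_p\Big(1-\frac1p\Big)\big(Z_p+c_p1_{p\nmid hk}\big)
\end{equation}
multiplied by
$$\frac1{2\pi i}\int_{(1/4)}\prod_{j\notin J}\GR(\tfrac12+\kappa+\beta_j+z)\prod_{j\in J}\GR(\tfrac12+\kappa+\beta_j-z)\frac{dz}z.$$
The complement of $J$ contributes the same expression to $T_{-\alpha}(k,h)$, except that $z$ is replaced by $-z$ in the gamma factors. By Cauchy's theorem the two integrals add up to $\Gamma_\beta(0)$.

We compare this with (\ref{eq:M}). The series
$$\sum_{(q,hk)=1}\frac{\phi^*(q)}{\phi(q)q^w}\prod_{p\mid q}Z_p^{-1}$$
is $\zeta(w)$ times a product that converges absolutely for $\Re w\ge\epsilon$. By Mellin inversion and the second formula for $c_p$, the term $J$ of (\ref{eq:M}) equals $\Gamma_\beta(0)$ times (\ref{eq:main}), up to $O(Q^\epsilon(h'k')^{-1/2})$. So these poles give exactly $M_\alpha(h,k)$, with an error that sums to $O(Q^\epsilon)$.

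\medskip
\emph{The poles near $r=1/4$.} If $\kappa=1$, then $\gamma(w)$ is regular at $0$ and there are no further poles. If $\kappa=0$, then $\gamma(w)\sim2/w$, and (\ref{eq:Hpole}) gives the contribution
\begin{equation}\label{eq:sec}
\Gamma_\alpha(0)\sum_{i=1}^4\gamma(\tfrac12-\alpha_i)\widetilde W(\tfrac12-\alpha_i+\sigma)Q^{1/2-\alpha_i+\sigma}\mathcal D_i(\tfrac14-\tfrac{\alpha_i}2).
\end{equation}
By (\ref{eq:Dbound}), this adds $O(Q^\epsilon\sqrt{QN})$ to the sum over $h$ and $k$.

\medskip
We now use Lemma \ref{lem:tail} for $g>C$ and (\ref{eq:E1}) for $g\le C$, for both terms of Lemma \ref{lem:afe}. The total error is
$$\ll Q^\epsilon\big(QC^{-3/2}+CN(Q/N)^{7/32}+\sqrt{QN}\big),$$
and we choose $C=(Q/N)^{5/16}$.

It remains to remove the spacing conditions on the shifts. Given $|\alpha_j|\le1/\log Q$, replace $\alpha_j$ by $\alpha_j+jz$. The conditions hold at all but finitely many points of the circle $|z|=3/\log Q$. Since $S_\alpha-M_\alpha$ is holomorphic in $z$, continuity and the maximum principle give our main result.

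\begin{theorem}\label{thm:main}
Let $Q$ be large, $1\le N\le Q$ and $|\alpha_j|\le1/\log Q$. For either parity, and for all complex numbers $x_h,y_k$ of modulus at most $1$,
$$\sum_{h,k\le N}\frac{x_hy_k}{\sqrt{hk}}S_\alpha(h,k)
=\sum_{h,k\le N}\frac{x_hy_k}{\sqrt{hk}}M_\alpha(h,k)+O\big(Q^{1+\epsilon}(N/Q)^{15/32}\big).$$
The implied constant depends only on $\epsilon$ and $W$.
\end{theorem}

When $N=1$ we take $C=2Q$ and use (\ref{eq:E2}). The error is then $O(Q^{7/32+\epsilon})$, so the terms (\ref{eq:sec}) become visible. Put $\alpha_j=jz$ and average over $|z|=3/\log Q$. Each term of (\ref{eq:sec}) has a triple pole at $z=0$, so the average is $Q^{1/2}$ times a polynomial in $\log Q$ of degree at most $3$.

To find the leading coefficient, note that
$$\sum_iQ^{\sigma-\alpha_i}\prod_{j\ne i}(\alpha_j-\alpha_i)^{-1}\longrightarrow\tfrac16\log^3Q\qquad(\alpha\to0).$$
Also, at $\alpha=0$ and with $w=p^{-1/2}$, formula (\ref{eq:Dp}) gives
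\begin{align*}
\mathcal D_{i,p}(\tfrac14)-c_p&=\frac1{1-w}\Big(\frac{1-w^2}{(1-w)^3}-\frac{w(1-w^3)}{(1-w^2)^3}\Big)\\
&=\frac{1+3w+5w^2+3w^3+w^4}{(1-w^2)^3}.
\end{align*}
The two terms of Lemma \ref{lem:afe} contribute equally, and we arrive at the following.

\begin{theorem}\label{thm:second}
We have
$$\sum_q\frac{W(q/Q)}{\phi(q)}\sumflat_{\chi\bmod q}|L(1/2,\chi)|^4
=\frac{M_0(1,1)}{\Gamma_0(0)}+Q^{1/2}P(\log Q)+O(Q^{7/32+\epsilon}).$$
For odd characters $P=0$. For even characters $P$ is a polynomial of degree at most $3$, and its cubic coefficient is
$$\frac{\zeta(\frac12)^3\widetilde W(\frac12)}3\prod_p\Big(1-\frac1{\sqrt p}\Big)^3
\Big(1+\frac3{p^{1/2}}+\frac5p+\frac3{p^{3/2}}+\frac1{p^2}+\Big(1-\frac1p\Big)^3c_p\Big).$$
The product converges absolutely and is positive.
\end{theorem}

\begin{remark}
The loss of $Q^{7/32}$ in Theorem \ref{thm:second} comes only from exceptional eigenvalues. Under Selberg's eigenvalue conjecture, the same proof, with the contours moved to $\Re r=\frac12-\epsilon$ and $\Re z=-\frac12+\epsilon$, gives the error $O(Q^\epsilon)$. This is square-root cancellation among all the characters in the sum.
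\end{remark}

\begin{remark}
Formulas (\ref{eq:spec}) and (\ref{eq:hecke}) are a fourth-moment counterpart of the reciprocity formula in {\rm [C]}. They express the moment twisted by $\chi(h)\overline\chi(k)$ through fourth moments of $L(s,f)$ in two families. In one the level divides $kg^2$ and $h$ enters as a Hecke operator; in the other $h$ and $k$ are exchanged. The average over $q$ is essential to this argument, and we obtain no asymptotic formula for an individual modulus.
\end{remark}

\end{document}
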